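# The tangle hypothesis in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baez–Dolan tangle hypothesis in every dimension and codimension: framed $n$-dimensional tangles in $\mathbb R^{n+k}$ form the free $E_k$-monoidal $(\infty,n)$-category with duals on one object. We also prove the version with arbitrary tangential structure, and deduce the cobordism hypothesis. The proof uses no Morse theory. It cuts tangles along cubical grids and reduces the theorem to a calculation with companions and conjoints in the plane.

## 1. Introduction

Fix $n,k\ge1$ and put $N=n+k$. Let $\mathrm{Gr}$ be the Grassmannian of $n$-planes in $\mathbb R^N$, based at $V_0=0\times\mathbb R^n$. Given a fibration $\theta:X\to\mathrm{Gr}$, a *$\theta$-structure* on an $n$-dimensional submanifold of $\mathbb R^N$ is a lift of its Gauss map. Submanifolds with $\theta$-structure form an $E_k$-monoidal $(\infty,n)$-category $\mathrm{Tang}^\theta_{n,k}$, whose definition is recalled in §7. The path fibration at $V_0$ gives the category $\mathrm{Tang}^{\rm fr}_{n,k}$ of framed tangles.

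An $E_k$-monoidal $(\infty,n)$-category $\mathcal C$ *has duals* if its objects have left and right duals and its $r$-morphisms have both adjoints for $0<r<n$. We write $\mathcal C^\simeq$ for its space of objects.

**Theorem A (tangle hypothesis).** The category $\mathrm{Tang}^{\rm fr}_{n,k}$ has duals. For every $E_k$-monoidal $(\infty,n)$-category $\mathcal C$ with duals, evaluation at the point is an equivalence
$$\mathrm{Map}_{E_k}(\mathrm{Tang}^{\rm fr}_{n,k},\mathcal C)\xrightarrow{\ \simeq\ }\mathcal C^\simeq .$$

**Theorem B.** For such $\mathcal C$ there is a local system of spaces $\mathcal F_{\mathcal C}$ on $\mathrm{Gr}$, with fibre $\mathcal C^\simeq$ at $V_0$, and an equivalence
$$\mathrm{Map}_{E_k}(\mathrm{Tang}^{\theta}_{n,k},\mathcal C)\simeq\Gamma(X;\theta^*\mathcal F_{\mathcal C}),$$
natural in $\theta$ and $\mathcal C$.

**Corollary C (cobordism hypothesis).** Let $\mathcal C$ be a symmetric monoidal $(\infty,n)$-category with duals. Then $\mathrm{Map}^\otimes(\mathrm{Bord}^{\rm fr}_n,\mathcal C)\simeq\mathcal C^\simeq$. The group $O(n)$ acts on this space, and $\mathrm{Map}^\otimes(\mathrm{Bord}^{H}_n,\mathcal C)\simeq(\mathcal C^\simeq)^{hH}$ for every structure group $H\to O(n)$.

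### Previous results

Baez and Dolan conjectured Theorem A [BD]. Lurie formulated it for $(\infty,n)$-categories and sketched a proof [Lu, §4.4]. Ayala and Francis derived it from a conjecture on factorization homology [AF1], and proved it unconditionally for $n=1$ [AF2].

The symmetric monoidal limit has complete proofs for $n=1$ [Har] and for bicategories [SP, Ps]. Grady and Pavlov treat that limit for all $n$, using handle decompositions, in the preprint [GP].

To my knowledge, Theorems A and B had no complete proof for any $n\ge2$. They are the new results of this paper. Corollary C receives an independent proof.

Riva and Rovelli [RR] proposed to approach these questions through lax cubes. They freely added right adjoints to an $(\infty,1)$-category by gluing companion squares to conjoint squares, and conjectured a relation with tangles in higher dimensions. Abellán has since described the free addition of adjoints to $(\infty,2)$-categories [Ab]. We use the gluing idea of [RR], but apply the cubes functor to the target of a field theory.

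### The method

A field theory assigns a lax cube to each box transverse to a submanifold $W\subset\mathbb R^N$. For fixed $W$, such labellings form a sheaf on $W$ (§3).

The main step shows that this sheaf is unchanged when $W$ is sheared in two adjacent coordinates (§5). After fixing the other coordinates, this becomes a problem about planar graphs (§4).

Every graph of a polynomial map is obtained from a coordinate plane by such shears. On these graphs the sheaf is therefore constant, with stalk $\mathcal C^\simeq$ (§6). Scanning then computes all cubical field theories (§7), and folding identifies them with the usual globular ones (§8).

Scanning comes from [GMTW], folding goes back to [ABS], and locality by subdivision also underlies [GP]. The use of polynomial shears is borrowed from Andersén–Lempert theory.

## 2. Categorical tools

All limits, colimits and quotients are homotopical unless called strict.

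An $N$-simplicial space $Y$ has $N$ *directions*. Fixing the degrees $m$ in the directions outside a set $A$ gives an *$A$-slice* $Y_m$. We call $Y$ an *$N$-uple Segal space* if all slices in a single direction are Segal spaces, and *complete* if all these slices are complete. An *$N$-fold* Segal space is an $N$-uple one that is constant in $m_{l+1},\dots,m_N$ whenever $m_l=0$. We model $(\infty,N)$-categories by complete $N$-fold Segal spaces.

Write $\boxtimes$ for the external product. Let $\square^A$ be the representable object of degree $1$ in the directions of $A$ and degree $0$ in the others. Put $\mathbb S^A=\square^A/\partial\square^A$. A cell $\square^A\to Y$ is *$l$-invertible* if it is an invertible arrow of its slice in direction $l$. Such cells are closed under composition in every direction.

In a double Segal space $\mathbb E$, the first direction is horizontal and the second vertical. Its underlying $2$-fold Segal space is
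$$(\mathrm{Hor}\,\mathbb E)_{a,b}=\mathbb E_{a,b}\times_{(\mathbb E_{0,b})^{a+1}}(\mathbb E_{0,0})^{a+1}.$$

Let $\mathsf C^+_{a,b}$ be the set of monotone maps $[a]\times[b]\to[1]$, and $\mathsf C^-_{a,b}$ the set of monotone maps $[a]^{\rm op}\times[b]\to[1]$. These are the walking companion pair and the walking conjoint pair. Each has two objects, one nondegenerate horizontal arrow and one nondegenerate vertical arrow. For the elementary properties of companions and conjoints, see [Sh].

Let $\otimes$ be the biclosed Gray tensor product [Ca]. For an $(\infty,N)$-category $\mathcal B$, put
$$\mathrm{Sq}^N(\mathcal B)_m=\mathrm{Map}([m_1]\otimes\dots\otimes[m_N],\mathcal B).$$

### Quoted results

We use four results from higher category theory. None involves manifolds.

**(Q1)** ([Ru, Theorem B]; [LR, Theorem A].) Let $\mathbb D$ be a complete double Segal space. The restrictions from $\mathrm{Map}(\mathsf C^+,\mathbb D)$ to $\mathbb D_{1,0}$ and to $\mathbb D_{0,1}$ are monomorphisms, with image the arrows that belong to a companion pair. Reversing a direction gives the same statement for $\mathsf C^-$ and conjoint pairs.

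**(Q2)** (The effectivity theorem of [Lo]; see also [LR].) Consider double Segal spaces $\mathbb E$ that are complete in the vertical direction and in which every vertical arrow has a companion. They are equivalent to essentially surjective functors $\mathcal V\to\mathcal H$ from an $(\infty,1)$-category to an $(\infty,2)$-category. Here $\mathbb E$ consists of lax squares in $\mathcal H$ with vertical sides lifted to $\mathcal V$. Thus $\mathcal V=\mathbb E_{0,\bullet}$, $\mathcal H$ is the completion of $\mathrm{Hor}\,\mathbb E$, and $\mathcal V\to\mathcal H$ takes an arrow to its companion.

**(Q3)** ([KN, Theorem A and §1.2].) The underlying $N$-fold Segal space of $\mathrm{Sq}^N\mathcal B$ is naturally $\mathcal B$. Hence $\mathrm{Map}(Y,\mathrm{Sq}^N\mathcal B)\simeq\mathrm{Map}(Y,\mathcal B)$ for every $N$-fold Segal space $Y$.

**(Q4)** ([JFS, Proposition 7.13 and the discussion after it]; compare [JFR, Proposition 3.2].) Suppose the $r$-morphisms of $\mathcal B$ have both adjoints for $1\le r\le d$. Then the $r$-morphisms of its lax and oplax arrow categories have both adjoints for $1\le r\le d-1$.

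In (Q4), an $r$-morphism consists of two $r$-morphisms of $\mathcal B$ and an $(r+1)$-dimensional filler. The cited proposition constructs its adjoint on one side, by taking adjoints of these three morphisms and then a mate of the new filler. Under our hypothesis these operations are reversible. So every $r$-morphism arises in this way, which gives its adjoint on the other side.

### Flexible objects

**Definition 2.1.** A complete $N$-uple Segal space is *flexible* if every slice in two adjacent directions is local for the four inclusions of a nondegenerate arrow into $\mathsf C^+$ or $\mathsf C^-$.

By (Q1), this says that in these slices every horizontal or vertical arrow belongs to a companion pair and to a conjoint pair. Flexible objects therefore form a reflective subcategory closed under filtered colimits. For $N=2$, flexibility is preserved by reversing or exchanging the directions.

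A map is a *local equivalence* if it induces an equivalence on maps into every flexible object. It is a *local epimorphism* if it induces a monomorphism. We use the same terms for pointed objects.

**Lemma 2.2.**

(a) If $\mathcal B$ has both adjoints for $r$-morphisms, $0<r<N$, then $\mathrm{Sq}^N\mathcal B$ is flexible.

(b) Every flexible double Segal space is $\mathrm{Sq}^2\mathcal K$ for some $(\infty,2)$-category $\mathcal K$.

*Proof.* (a) The Segal and completeness conditions hold because $\otimes$ preserves colimits in each variable. Flexible objects are closed under limits, so we may assume that the fixed degrees of the slice are $0$ or $1$. The slice is then $\mathrm{Sq}^2\mathcal K$, where $\mathcal K$ is obtained from $\mathcal B$ by taking a lax or oplax arrow category at most $N-2$ times and passing to the underlying $(\infty,2)$-category.

By (Q4), the $1$-morphisms of $\mathcal K$ have both adjoints. In $\mathrm{Sq}^2\mathcal K$ companions always exist, and conjoint pairs are adjunctions.

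(b) Suppose $\mathbb D$ is complete and all its vertical arrows have companions. Then $\mathrm{Hor}\,\mathbb D$ is complete. By (Q1), the functor $\mathcal V\to\mathcal H$ of (Q2) satisfies:

($*$) It is an equivalence on spaces of objects and a monomorphism on spaces of arrows.

If $\mathbb D$ is flexible, this functor is also surjective on arrows. Hence $\mathbb D\simeq\mathrm{Sq}^2\mathcal H$. ∎

**Lemma 2.3.** Let $\mathbb E$ be a double Segal space in which every vertical arrow has a companion, and let $\mathbb D$ be a complete double Segal space. Then
$$\mathrm{Map}(\mathbb E,\mathbb D)\to\mathrm{Map}(\mathrm{Hor}\,\mathbb E,\mathbb D)$$
is a monomorphism. Its image consists of the maps taking companions of vertical arrows to companions of vertical arrows.

*Proof.* Complete each Segal space $\mathbb E_{a,\bullet}$, obtaining $\widehat{\mathbb E}$. Its horizontal Segal maps are fully faithful, since completion preserves mapping spaces.

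They are also essentially surjective. An object of the target is a string of horizontal arrows $h_r$ joined by invertible vertical arrows $v_r$. Replace $h_r$ by its composite with the companion of $v_r$. The binding square of an invertible arrow is vertically invertible, so this gives an equivalent string that is composable in $\mathbb E$.

Thus (Q2) applies to $\widehat{\mathbb E}$ and gives $\mathcal V\to\mathcal H$. The map $\mathrm{Hor}\,\mathbb E\to\mathrm{Hor}\,\widehat{\mathbb E}$ is surjective on objects. By the same argument it is a completion on hom-objects. So $\mathcal H$ is also the completion of $\mathrm{Hor}\,\mathbb E$.

We may discard from $\mathbb D$ the vertical arrows without companions, since this changes neither mapping space. Then $\mathbb D$ corresponds to a functor $\mathcal V'\to\mathcal H'$ satisfying ($*$). The map in the statement becomes
$$\mathrm{Map}(\mathcal V\to\mathcal H,\ \mathcal V'\to\mathcal H')\to\mathrm{Map}(\mathcal H,\mathcal H'),$$
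and the assertion follows from ($*$). ∎

### Arguing fibre by fibre

Let $P$ be a manifold or a disjoint union of convex polyhedra. A *family* over $P$ is a multisimplicial topological space $Y$ over $P$, each of whose terms is open in a product $P\times K$, with $K$ a disjoint union of convex polyhedra. We use the same letter for its total homotopy type and write $Y_t$ for its fibres.

Let $\mathcal L$ be the category of complete Segal spaces, of flexible objects, or of pointed flexible objects. Each is compactly generated. Let $L$ be the reflection onto $\mathcal L$. Write $p^*$ for the constant sheaf functor on $P$ and $p_\sharp$ for its left adjoint.

**Lemma 2.4.** There is a functor $Y\mapsto[Y]\in\mathrm{Shv}(P)\otimes\mathcal L$ with stalks $LY_t$ and with $p_\sharp[Y]\simeq LY$. Equivalences in $\mathrm{Shv}(P)\otimes\mathcal L$ are detected on stalks. Consequently:

(a) A map of families, or of colimits of families, that is an $L$-equivalence on all fibres is an $L$-equivalence.

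(b) If $LY_t\to LY'_t$ is an epimorphism for all $t$, so is $LY\to LY'$. In that case, a map from $Y$ to $\mathbb D\in\mathcal L$ extends to $Y'$ if its restriction to each $Y_t$ extends to $Y'_t$.

*Proof.* For $E\subset P\times K$ open, let $\underline E$ be the sheafification of the presheaf sending $V$ to the simplicial set of maps $V\times\Delta^\bullet\to E$ over $P$. By convexity and openness, a map on $V\times\partial\Delta^r\cup\{t\}\times\Delta^r$ extends to $V\times\Delta^r$ after shrinking $V$. So the stalk of $\underline E$ at $t$ is $E_t$. Stalks detect equivalences of sheaves of spaces on $P$, because $P$ is locally of finite covering dimension [HTT, §7.2].

The functor $p_\sharp$ sends an open subset to its homotopy type [HA, Appendix A]. Evaluation therefore gives a natural map $p_\sharp\underline E\to E$. It is an equivalence for a product of an open set and a convex set. Both sides take open covers to colimits, so it is always an equivalence.

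Apply this construction termwise and reflect into $\mathcal L$, adding a base point in the pointed case. The category $\mathrm{Shv}(P)\otimes\mathcal L$ consists of the left exact functors $(\mathcal L^\omega)^{\rm op}\to\mathrm{Shv}(P)$, with stalks computed objectwise. So stalks detect equivalences there too. Stalks and $p_\sharp$ preserve colimits, which proves (a).

A map is an epimorphism exactly when its codiagonal is an equivalence. This gives the first part of (b). For the second, push out $[Y]\to[Y']$ along the adjoint map $[Y]\to p^*\mathbb D$. On each stalk, the resulting map out of $p^*\mathbb D$ is an epimorphism with a retraction, hence an equivalence. So it is an equivalence, and the extension exists. ∎

We will combine this lemma with *slicing*. The space $\mathrm{Map}(Y,\mathbb D)$ is the end of the spaces $\mathrm{Map}(Y_m,\mathbb D_{m'})$ of maps between $A$-slices. Suppose that the slices of $\mathbb D$ lie in $\mathcal L$ and that each $LY_m\to LY'_m$ is an epimorphism. Then $\mathrm{Map}(Y',\mathbb D)\to\mathrm{Map}(Y,\mathbb D)$ is a monomorphism, and a map extends exactly when each of its slices does.

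## 3. Grids

A *box* $\sigma\subset\mathbb R^N$ is a product of compact intervals, some of which may be points. Let $B(\sigma)$ be the set of directions in which it has positive length. An *open box* is a product of open intervals.

A *grid* $g$ of degree $m$ consists of numbers $g^l_0\le\dots\le g^l_{m_l}$ for each direction $l$, called its *walls*. Its *faces* are the boxes whose endpoints are walls, and $|g|$ is the largest face. Its *cells* are the subgrids obtained by choosing two consecutive walls in each direction of positive degree. We regard a box $\sigma$ as a grid of shape $\square^{B(\sigma)}$.

A *wall system* on an open set $O\subset\mathbb R^N$ consists of open subsets $O_B\subset O$, for $B\subset\{1,\dots,N\}$, which increase with $B$ and satisfy $O_{\{1,\dots,N\}}=O$. A grid is *allowed* if each face $\sigma$ lies in $O_{B(\sigma)}$. This is an open condition.

Allowed grids with $|g|\subset U$ form an $N$-simplicial topological space $G(U)$, and we put $G=G(O)$. Fixing a grid $\gamma$ in some directions induces a wall system in the others. The slices of $G$ are families over the space of all $\gamma$.

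An allowed grid is an *$l$-cylinder* if all its cross-sections $x_l=c$ are allowed. This is also an open condition.

Given countable dense sets $R_1,\dots,R_N\subset\mathbb R$, let $G^R$ be the multisimplicial *set* of allowed grids with walls in the $R_l$.

**Lemma 3.1.** For a complete $N$-uple Segal space $\mathbb D$, the restriction $\mathrm{Map}(G,\mathbb D)\to\mathrm{Map}(G^R,\mathbb D)$ is a monomorphism. Its image consists of the maps that, for every $l$, send boxes which are $l$-cylinders to $l$-invertible cells.

*Proof.* Let $G^{(l)}$ have arbitrary topologized walls in the directions $\le l$, and discrete walls from $R$ in the others. Consider $G^{(l-1)}\to G^{(l)}$, and fix a grid in the directions other than $l$. It induces a wall system $O_0\subset O_1$ on the line.

Over each component $I$ of $O_1$, the map of fibres is equivalent to the nerve of
$$R_l\cap O_0\cap I\longrightarrow\pi_0(O_0\cap I).$$
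This is a surjection of linearly ordered sets. It is therefore the localization at the arrows $c\le c'$ with $[c,c']\subset O_0$, as one sees on finite subsets.

By Lemma 2.4(b) and slicing, maps out of $G^{(l)}$ are the maps out of $G^{(l-1)}$ that invert the $l$-cylinders. By the Segal condition it suffices to test boxes. Any such box can be moved through $l$-cylinders to one with all coordinates in $R$. Induction on $l$ finishes the proof. ∎

Call a wall system *refinable* if it has two properties:

1. The sets $R_l$ can be chosen so that every $R$-grid $g$ with $|g|\subset O$ is allowed. We call such $R$ *generic*.
2. Between any two walls of an allowed grid, a new wall can be inserted at a dense set of positions, keeping the grid allowed.

**Lemma 3.2.** For a refinable wall system and complete $\mathbb D$, the presheaf $U\mapsto\mathrm{Map}(G(U),\mathbb D)$ is a sheaf. For generic $R$, it suffices in Lemma 3.1 to test the cylinders subordinate to any given open cover.

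*Proof.* Fix a generic $R$ and a cover $\{U_\alpha\}$ of $U$. The Čech colimit of the $G^R(U_\alpha)$ is their union. Let $K^l\subset G^R(U)$ consist of the grids with $|g|=I_1\times\dots\times I_N$ such that every set
$$I_1\times\dots\times I_l\times\{u\},\qquad u\in I_{l+1}\times\dots\times I_N,$$
lies in some $U_\alpha$. Then $K^0=G^R(U)$, and $K^N$ is the union.

Fix the grid in the directions other than $l$. By compactness, $K^{l-1}$ becomes the disjoint union of the nerves of $R_l\cap I$, where $I$ runs over the components of an open subset of $\mathbb R$. The subcomplex $K^l$ consists of the simplices spanning certain intervals, which we call small. Subintervals of small intervals are small, and every point of $I$ has a small neighbourhood.

Hence the finite sets $F\subset R_l\cap I$ whose consecutive elements span small intervals are cofinal. For such $F$, the small simplices of $\Delta^F$ form a union of faces spanned by intervals, and this union contains the spine. Its inclusion in $\Delta^F$ is a Segal equivalence, by gluing these faces in order. So each $K^l\to K^{l-1}$ is a Segal equivalence, and $\mathrm{Map}(G^R(-),\mathbb D)$ is a sheaf.

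It remains to show that the condition of Lemma 3.1 is local. Let $b$ be an $l$-cylinder. Refine any cross-section of $b$ to an allowed grid whose new walls lie in $R$ and whose cells are subordinate to the cover. The same refinement works throughout a thin slab around that cross-section. By compactness, $b$ is a composite of finitely many such slabs, and hence of $l$-cylinders subordinate to the cover. ∎

**The main example.** Let $W$ be a smooth submanifold, closed in $O$. Let $O_B$ be the complement of the set of $q\in W$ with $T_qW+\mathbb R^B\ne\mathbb R^N$. A grid is allowed exactly when all its faces are transverse to $W$. This system is refinable by Sard's theorem. We write $G_W(U)$ for its space of grids.

## 4. Planar graphs

In this section $N=2$ and the coordinates are $(x,y)$. We use standard facts about semialgebraic sets [BCR].

A *planar graph* consists of a semialgebraic open set $O$, a closed semialgebraic subset $\Gamma\subset O$, and a finite set $\Sigma\subset\Gamma$ of *vertices*. We require $\Gamma\setminus\Sigma$ to be a real analytic curve whose components, the *edges*, are open arcs.

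In the associated wall system, points must avoid $\Gamma$, while segments must avoid $\Sigma$ and be transverse to the edges. This system is refinable. Denote its grid spaces by $G_\Gamma(U)$ and $G_\Gamma$.

**Lemma 4.1.** For each edge choose an allowed horizontal or vertical segment that meets $\Gamma$ exactly once, in that edge. Up to local equivalence, $G_\Gamma(O\setminus\Sigma)$ is obtained from the constant bisimplicial space $O\setminus\Gamma$ by attaching these segments as arrows.

*Proof.* If $U$ is an open box missing $\Gamma$, then $G_\Gamma(U)$ is termwise contractible. By Lemma 3.2, the map from the constant object $U$ to $G_\Gamma(U)$ is therefore a local equivalence for every open $U$ missing $\Gamma$.

Next let $U=I\times J$ be a small open box around a point $p=(a,c)$ of an edge, in which $\Gamma$ is the graph of a function $f:I\to J$. We claim that any vertical segment crossing the graph defines a local equivalence $[1]\to G_\Gamma(U)$. All such segments lie in one path component. Since $f$ is analytic, there are three cases.

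*The function $f$ is constant.* The map is a termwise equivalence.

*The derivative $f'$ has no zero.* A grid is allowed exactly when its vertices avoid the graph. Using $f(x)$ as a coordinate, the grids with a given pattern of signs of $y-f(x)$ form a convex set. The patterns that occur are exactly the monotone ones. So $G_\Gamma(U)\simeq\mathsf C^+$ if $f'<0$, and $G_\Gamma(U)\simeq\mathsf C^-$ if $f'>0$. The claim holds by Definition 2.1.

*The only zero of $f'$ is $a$.* Let $G^\le$, $G^\ge$ and $G^=$ consist of the grids lying in $x\le a$, $x\ge a$ and $x=a$. As in the previous case, $G^\le$ and $G^\ge$ are each equivalent to $\mathsf C^+$ or $\mathsf C^-$, and $G^=$ is their common vertical arrow. It remains to see that
$$G^\le\sqcup_{G^=}G^\ge\to G_\Gamma(U)$$
is a local equivalence. Fix the $y$-walls. If none equals $c$, the fibre of the target is a linear order, which is the wedge of its two halves at the component of $a$. If one equals $c$, the fibre of $G^=$ is empty, and the fibre of the target is the disjoint union of its two halves. Lemma 2.4(a) and slicing prove the claim.

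Now let $\mathbb D$ be flexible and fix a map $G_\Gamma(O\setminus\Gamma)\to\mathbb D$. Its extensions form a sheaf on $O\setminus\Sigma$ that is terminal off $\Gamma$, that is, a sheaf on the union of the edges. By the claim and its transpose, this sheaf is locally constant. Its stalk is computed by any crossing segment, as the space of arrows with the prescribed endpoints. The edges are contractible, so the lemma follows. ∎

The pushout in the third case is the gluing of a companion to a conjoint used in [RR], when $f'$ changes sign.

Let $p=(a,c)$ be a vertex. Let $b=[a_0,a_1]\times[c_0,c_1]\subset O$ contain $p$ in its interior and contain no other vertex. Call $b$ *adapted* if $\Gamma\cap b$ is a union of $p$ and finitely many pieces of the following kinds:

- a vertical segment from $p$ to the top or bottom side;
- the graph of a continuous function from $[a_0,a]$ or $[a,a_1]$ to $(c_0,c_1)$, smooth away from $a$ and equal to $c$ at $a$.

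Adapted boxes are allowed. By the local structure of semialgebraic curves, arbitrarily small ones exist: choose a small height, and then a much smaller width.

**Lemma 4.2.** Choose disjoint adapted boxes at the vertices. Up to local equivalence, $G_\Gamma$ is obtained from $G_\Gamma(O\setminus\Sigma)$ by attaching these boxes as squares along their boundaries.

*Proof.* By Lemma 3.2 we may assume that $O$ is an open box with one vertex $p$. Choose a generic $R$, and move the given box slightly so that its coordinates lie in $R$.

Fix $\xi:G_\Gamma(O\setminus p)\to\mathbb D$. No cylinder contains $p$. So by Lemma 3.1, extending $\xi$ to $G_\Gamma$ is the same as extending its restriction to $G^R_\Gamma$.

For an $R$-box $b=[a_0,a_1]\times[c_0,c_1]$ around $p$, let $Q_1=Q_1^-\cup Q_1^+$ be the ordered set of available $x$-walls that are $\le a_0$ or $\ge a_1$. Define $Q_2$ similarly, and put
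$$H_b=G^R_\Gamma(O\setminus p)\cup(Q_1\boxtimes Q_2).$$
The inclusion of the intersection of these two pieces into $Q_1\boxtimes Q_2$ is the pushout-product of the maps $Q_r^-\sqcup Q_r^+\to Q_r$. Each of these maps is, up to Segal equivalence, a pushout of $\partial[1]\to[1]$. So $H_b$ is obtained by attaching the single square $b$. Extensions of $\xi$ to $H_b$ thus form the space $\mathrm{Fill}(b)$ of squares in $\mathbb D$ with boundary $\xi(\partial b)$.

Starting from the given box, choose nested adapted $R$-boxes $b_r$ shrinking to $p$, each obtained from the previous one by moving one side through adapted boxes. This is possible because the vertical sides can always be moved towards $p$. Once the box is narrow enough, its top or bottom can be moved to any prescribed closer position.

The union of the $H_{b_r}$ is $G^R_\Gamma$, so the space of extensions is $\lim_r\mathrm{Fill}(b_r)$. Each transition map is composition with the image of a cylinder, which is invertible. The limit is therefore $\mathrm{Fill}(b_0)$. ∎

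Let $h$ be a polynomial and put $\phi_t(x,y)=(x,y+th(x))$. Applying $\phi_t$ to $(O,\Gamma,\Sigma)$ gives planar graphs $\Gamma_t$, and a family $G_{\Gamma_\bullet}$ over $\mathbb R$.

**Proposition 4.3.** Every inclusion $G_{\Gamma_t}\to G_{\Gamma_\bullet}$ is a local equivalence.

*Proof.* Choose segments and adapted boxes for $\Gamma_{t_0}$. The same choices work for all $t$ in an interval $I$ around $t_0$. For the boxes, this uses that $\phi_t$ preserves each vertical line.

The complements of the graphs form a trivial family. By Lemmas 4.1, 4.2 and 2.4, the sheaf $[G_{\Gamma_\bullet}]$ is obtained over $I$ from constant sheaves by two pushouts. The constant sheaf functor on $I$ is fully faithful and preserves colimits, so this sheaf is constant on $I$.

It is thus locally constant on $\mathbb R$, and every stalk maps by an equivalence to $p_\sharp[G_{\Gamma_\bullet}]$. ∎

For flexible $\mathbb D$, a map $\xi:G_\Gamma\to\mathbb D$ therefore extends uniquely to the family. This gives *transports* $\xi_t:G_{\Gamma_t}\to\mathbb D$. By uniqueness, transport commutes with shrinking $O$, with enlarging $\Gamma$ and $\Sigma$, and with maps of flexible targets.

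Near a vertex $p$, the graph is a finite union of half-branches, each $C^1$ up to $p$. Let $\ell$ be the horizontal or vertical direction, and suppose that no branch is tangent to $\ell$ at $p$. Work in a small open box around $p$ in which the branches are nowhere parallel to $\ell$.

An *$\ell$-box* is a box with $p$ in its interior whose two sides perpendicular to $\ell$ miss $\Gamma$. These boxes are allowed and form a neighbourhood basis. Any two are joined by a path of $\ell$-boxes: first bring the sides parallel to $\ell$ close to $p$, then move the other sides.

Call $\xi$ *$\ell$-regular at $p$* if it sends the $\ell$-boxes to squares that are invertible in the direction perpendicular to $\ell$.

**Lemma 4.4.**

(a) Suppose that for all $t$ in an interval, no branch of $\Gamma_t$ is tangent to $\ell$ at $\phi_t(p)$. Then $\ell$-regularity of $\xi_t$ at $\phi_t(p)$ is independent of $t$ in that interval.

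(b) Suppose that all branches at $p$ have finite nonzero slopes of the same sign. Then horizontal and vertical regularity at $p$ are equivalent.

*Proof.* (a) A small $\ell$-box remains one for nearby $t$. Its image then varies along a path in $\mathbb D_{1,1}$.

(b) After reversing a direction, assume that the slopes are negative. Work in a neighbourhood where they stay negative. Write $\mathbb D=\mathrm{Sq}^2\mathcal K$ by Lemma 2.2(b), so that each allowed two-dimensional box determines a $2$-morphism of $\mathcal K$.

If the box misses $p$, this $2$-morphism is invertible. Indeed, after subdivision each piece comes from a constant map or from a map $\mathsf C^+\to\mathrm{Sq}^2\mathcal K$, by the proof of Lemma 4.1. By (Q1), such a map is induced by an arrow $[1]\to\mathcal K$, so its squares commute.

Let $b'\subset\operatorname{int}b$ be boxes around $p$ in general position. The $2$-morphism of $b$ is a pasting of that of $b'$ with eight invertible ones. So it is invertible if that of $b'$ is.

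Finally, the sides of an $\ell$-box that miss $\Gamma$ go to invertible arrows. Hence $\ell$-regularity says precisely that the $2$-morphism of an $\ell$-box is invertible. Both kinds of box form neighbourhood bases, which proves (b). ∎

## 5. Invariance under shears

Return to arbitrary $N$. An *elementary shear* is a flow $\phi_t$ that replaces $x_j$ by $x_j+th(x_i)$ and fixes the other coordinates, where $|i-j|=1$ and $h$ is a polynomial.

**Theorem 5.1.** Let $W\subset\mathbb R^N$ be a smooth semialgebraic submanifold, closed as a subset, and let $U$ be a semialgebraic open set. Put $W_t=\phi_tW$ and $U_t=\phi_tU$. Every fibre inclusion
$$G_{W_t}(U_t)\to G_{W_\bullet}(U_\bullet)$$
is a local equivalence.

*Proof.* It suffices to treat the fibre at $0$. Let $\mathbb D$ be flexible and let $\Xi:G_W(U)\to\mathbb D$ be a map. Write points as $(p,z)$, where $p=(x,y)=(x_i,x_j)$ and $z$ comprises the other coordinates.

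Fix a grid $\gamma$ of degree $m$ in the $z$-directions. By Lemma 2.4(b) and slicing, it suffices to prove two things over each $\gamma$: the map of bisimplicial fibres is a local epimorphism, and the map to $\mathbb D_m$ induced by $\Xi$ extends along it.

*Step 1: the planar wall system.* Let $O\subset\mathbb R^2$ be the semialgebraic open set carrying the wall system induced by $\gamma$. For $z\in|\gamma|$, let $B(z)$ be the set of $z$-directions $l$ for which $z_l$ is not a wall. For $p\in O$ and $(p,z)\in W$, put
$$K(p,z)=\mathbb R^2\cap\bigl(T_{(p,z)}W+\mathbb R^{B(z)}\bigr).$$
This is the image of the differential of the projection $W\cap(O\times\sigma)\to O$, where $\sigma$ is the smallest face containing $z$.

Let $\Lambda(p,z)$ be the set of lines through $0$ in $\mathbb R^2$ that contain $K(p,z)$. Take it to be empty if $(p,z)\notin W$. Put $\Lambda_p=\bigcup_z\Lambda(p,z)$.

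The relation $\ell\in\Lambda(p,z)$ is closed and semialgebraic. Indeed, it is the union over the faces $\sigma$ of the conditions that $z\in\sigma$ and that $\ell\oplus\mathbb R^{B(\sigma)}$ is not transverse to $W$ at $(p,z)$. By compactness, the relation $\ell\in\Lambda_p$ is closed too.

In the induced wall system, a point $p$ is allowed when $\Lambda_p=\emptyset$. A segment of direction $\ell$ may pass through $p$ when $\ell\notin\Lambda_p$. Write $G_\Lambda$ for its grid space. The wall system for $W_t$ is given by $\Lambda^t=d\phi_t(\Lambda)$.

By Sard's theorem, the set $\Gamma$ of points with $\Lambda_p\ne\emptyset$ has dimension at most one. At all but finitely many of its points, $\Lambda_p=\{T_p\Gamma\}$. Otherwise, semialgebraic choice would give a smooth arc $(p(u),z(u))$ in $W$, with $B(z(u))$ constant and $p'(u)\notin K(p(u),z(u))$. This contradicts the definition of $K$.

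Choose a finite set $\Sigma\subset O$ containing the exceptional points, and add it to $\Gamma$. If $\Sigma$ is large enough, we obtain a planar graph with $G_\Gamma\subset G_\Lambda$.

*Step 2: reduction to regularity.* For generic $R$ we have $G_\Gamma^R=G_\Lambda^R$. So $G_\Gamma\to G_\Lambda$ is a local epimorphism by Lemma 3.1. We claim:

($\dagger$) A map out of $G_\Gamma$ extends to $G_\Lambda$ exactly when it is $\ell$-regular at $p$ for every $p\in\Sigma$ and every coordinate direction $\ell\notin\Lambda_p$.

The tangents of the branches at $p$ lie in $\Lambda_p$ by closedness, so this condition makes sense. By Lemma 3.2, only small cylinders of $G^R_\Lambda$ need to be tested. Those missing $\Sigma$ are cylinders of $G_\Gamma$. Those containing $p\in\Sigma$ are exactly the small $\ell$-boxes with $\ell\notin\Lambda_p$. This proves ($\dagger$).

The same holds at every time $t$. In the square
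$$\begin{array}{ccc}G_\Gamma&\longrightarrow&G_{\Gamma_\bullet}\\ \downarrow&&\downarrow\\ G_\Lambda&\longrightarrow&G_{\Lambda^\bullet}\end{array}$$
the top map is a local equivalence by Proposition 4.3. The vertical maps are local epimorphisms, the right one by Lemma 2.4(b). So the bottom map is a local epimorphism.

Let $\xi:G_\Gamma\to\mathbb D_m$ be induced by $\Xi$. By Lemma 2.4(b) and ($\dagger$), it remains to prove the following. For every $t$, every $p\in\Sigma$ and every coordinate direction $\ell\notin\Lambda^t_{\phi_t(p)}$, the transport $\xi_t$ is $\ell$-regular at $\phi_t(p)$. At $t=0$ this holds by ($\dagger$).

*Step 3: special cases.* The shear preserves the vertical direction. So for vertical $\ell$ the assertion follows from Lemma 4.4(a).

Let $\ell$ be horizontal. Identify lines with their slopes in $\mathbb R\cup\{\infty\}$. At $p$, the map $d\phi_t$ adds $c=th'(x)$ to slopes, so our hypothesis is $-c\notin\Lambda_p$. The complement of $-c$ is covered by three open sets:
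$$A_+=(-c,\infty),\qquad A_-=(-\infty,-c),\qquad A_\infty=\{\lambda:|\lambda|>|c|\}\cup\{\infty\}.$$

Suppose $\Lambda_p\subset A_\infty$. Then no slope in $\Lambda_p$ becomes horizontal between times $0$ and $t$. Horizontal regularity holds at time $0$ and persists by Lemma 4.4(a).

Suppose $\Lambda_p\subset A_+$ or $\Lambda_p\subset A_-$. Then vertical regularity holds at time $0$ and persists by Lemma 4.4(a). At time $t$, all slopes are finite, nonzero and of one sign. Lemma 4.4(b) gives horizontal regularity.

*Step 4: the general case.* We subdivide in the $z$-directions. Since $\Lambda_p$ omits a line, no $K(p,z)$ is zero. So each $\Lambda(p,z)$ has at most one element. The three sets
$$\{z\in|\gamma|:\Lambda(p,z)\subset A_\nu\},\qquad\nu\in\{+,-,\infty\},$$
therefore form an open cover of $|\gamma|$.

Partition the semialgebraic set $\{z\in|\gamma|:(p,z)\in W\}$ into finitely many smooth manifolds $Z_\alpha$, with $B(z)$ constant on each. Refine $\gamma$ to a grid $\gamma'$, of degree $m'$, whose cells are subordinate to the cover. By Sard's theorem, we can choose the new walls so that all their intersections are transverse to every $Z_\alpha$.

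Suppose that $z\in Z_\alpha$ lies on new walls in exactly the directions $D\subset B(z)$. Then $T_zZ_\alpha$ is contained in $T_{(p,z)}W\cap\mathbb R^{B(z)}$ and projects onto $\mathbb R^D$. Hence
$$T_{(p,z)}W+\mathbb R^{B(z)\setminus D}=T_{(p,z)}W+\mathbb R^{B(z)}.$$
So $p$ lies in the open set associated with $\gamma'$, and the sets $\Lambda(p,z)$ are unchanged by the refinement.

Consequently Step 3 applies with $\gamma$ replaced by any cell $\delta$ of $\gamma'$, after adding $p$ to its set of vertices. Choose the planar graph for $\gamma'$ to contain, on its domain, the graphs and vertices for $\gamma$ and for all the $\delta$. Transport commutes with the corresponding restrictions.

The transport for each $\delta$ is horizontally regular at $\phi_t(p)$. By the Segal condition, invertibility in $\mathbb D_{m'}$ is tested on the cells $\delta$. So the transport for $\gamma'$ is horizontally regular. Applying the composition map $\mathbb D_{m'}\to\mathbb D_m$ shows that $\xi_t$ is too. ∎

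## 6. Polynomial graphs

From now on $W$ has dimension $n$. Put
$$\overline G_W(U)=G_W(U)/G_W(U\setminus W).$$
For pointed flexible $\mathbb D$, the presheaf $F_W(U)=\mathrm{Map}_*(\overline G_W(U),\mathbb D)$ is a sheaf by Lemma 3.2. It is terminal off $W$, so we regard it as a sheaf on $W$.

A $k$-element set $S$ of directions is a *basis at* $q\in W$ if $T_qW\oplus\mathbb R^S=\mathbb R^N$. Let $E_S(U)$ be the space of allowed boxes $b\subset U$ with $B(b)=S$ that meet $W$ exactly once. The boundary of such a box misses $W$, so there is a natural map
$$c_S:E_S(U)_+\wedge\mathbb S^S\to\overline G_W(U).$$

Taking the intersection point maps $E_S(U)$ to the set of points of $U\cap W$ at which $S$ is a basis. This map is a family whose fibres are contractible, by shrinking boxes. So it is a weak equivalence, by Lemma 2.4.

**Proposition 6.1.** If $W$ is the graph of a polynomial map $\mathbb R^{S^c}\to\mathbb R^S$, then $c_S$ is a local equivalence for every open set $U$.

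*Proof.* Consider closed semialgebraic submanifolds $W\subset\mathbb R^N$ diffeomorphic to $\mathbb R^n$. Call a basis $T$ at $q$ *good* if a small $T$-box centred at $q$ defines a local equivalence $\mathbb S^T\to\overline G_W(\mathbb R^N)$. Call $W$ *standard* if all the sheaves $F_W$ are locally constant and every basis at every point is good.

*The coordinate plane $\mathbb R^{S^c}$ is standard.* Its only basis is $S$. Let $U$ be an open box meeting it. Then $G_W(U)$ is the union of two open subobjects: $G_W(U\setminus W)$, and the grids whose walls in the directions of $S$ are all nonzero. Recording the signs of those walls identifies the second subobject with $\square^S$ and the intersection with $\partial\square^S$. So $\overline G_W(U)\simeq\mathbb S^S$, compatibly with inclusions of open boxes.

*Adjacent exchanges preserve goodness.* Suppose $A\cup\{i\}$ and $A\cup\{j\}$ are bases at $q$, with $|i-j|=1$. Near $q$, the intersection of $W$ with $q+\mathbb R^{A\cup\{i,j\}}$ is a curve on which $dx_i$ and $dx_j$ do not vanish.

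Choose a small $A$-box $\sigma$ around $q$, and then a much smaller open box $O$ in the $(i,j)$-plane. We can arrange that $W$ misses $O\times\partial\sigma$, and that $W\cap(O\times\sigma)$ projects diffeomorphically to the graph of a function with nonzero derivative. By the second case in Lemma 4.1, products of planar grids with $\sigma$ define a map
$$(\mathsf C^\pm/\{0,1\})\wedge\mathbb S^A\to\overline G_W(\mathbb R^N).$$
Both $\mathbb S^{A\cup\{i\}}$ and $\mathbb S^{A\cup\{j\}}$ map to its source by local equivalences. So one of the two bases is good exactly when the other is.

*Elementary shears preserve standardness.* Let $W$ be standard. Apply Theorem 5.1 to $U$ and to $U\setminus W$. This identifies $F_W(U)$ with $F_{W_t}(U_t)$, naturally in semialgebraic $U$. Hence $F_{W_t}$ is locally constant.

Theorem 5.1 also shows that goodness of $T$ at $\phi_t(q)$ is locally constant in $t$, on the set of times when $T$ is a basis. Indeed, small $T$-boxes around $\phi_t(q)$ give homotopic maps into $\overline G_{W_\bullet}(\mathbb R^N)$.

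Let $T$ be a basis at some time. If it contains both or neither of the shear directions $i,j$, it is a basis at all times, and so is good. Otherwise put $A=T\setminus\{i,j\}$. At every time, the quotient of $\mathbb R^N$ by $T_{\phi_t(q)}W_t+\mathbb R^A$ is a line spanned by $e_i$ and $e_j$. So at least one of $A\cup\{i\}$ and $A\cup\{j\}$ is a basis. When both are, they are good together. By connectedness of $\mathbb R$, goodness propagates from time $0$.

*Polynomial graphs are standard.* The linear elementary shears generate $SL_N(\mathbb R)$. Powers of linear forms span the polynomials. So the map $x\mapsto x+f(x_{S^c})$, which carries $\mathbb R^{S^c}$ to the graph of $f$, is a composite of maps
$$x\mapsto x+c\,\mu(x)^de_a,$$
where $a\in S$ and $\mu$ is a nonzero linear form vanishing on $\mathbb R^S$. An element of $SL_N(\mathbb R)$ conjugates each of these to an elementary shear $x\mapsto x+c'x_1^de_2$. Hence the graph is standard.

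Finally, $c_S$ induces a map of sheaves
$$F_W(U)\to\mathrm{Map}\bigl(U\cap W,\mathrm{Map}_*(\mathbb S^S,\mathbb D)\bigr).$$
Both are locally constant on the contractible space $W$. The map is an equivalence on global sections because $S$ is good. So it is an equivalence. ∎

## 7. The space of all tangles

A *smooth space* is a sheaf of sets on smooth manifolds. Its homotopy type is the realization of its values on the extended simplices. We use two standard facts [MW, §2.4 and Appendix A]. Weak equivalences are detected by relative concordance classes of compact families. A strict pullback along a map with the concordance lifting property is a homotopy pullback.

For a map of smooth spaces $Y\to P$, there is an equivalence of homotopy types
$$Y\simeq\operatorname*{colim}_{\mathbb R^r\to P}\,Y\times_P\mathbb R^r. \tag{7.1}$$
This holds in presheaves on Euclidean spaces, and realization preserves colimits.

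Let $\Psi(P)$ be the set of triples $(U,W,\lambda)$ of the following kind:

- $U\subset P\times\mathbb R^N$ is open;
- $W$ is a submanifold, closed in $U$, and $W\to P$ is a submersion with $n$-dimensional fibres;
- $\lambda:W\to X$ is a continuous lift of the fibrewise Gauss map.

Given a smooth space $P\to\Psi$ and an open subspace $\mathcal U$ of its domain, let $G(\mathcal U)$ be the $N$-simplicial smooth space of pairs consisting of a parameter and a transverse grid in the corresponding fibre of $\mathcal U$. Define $\overline G(\mathcal U)$, $E_S(\mathcal U)$ and $c_S$ in the same way. When $\mathcal U$ is the whole domain, write $G(P)$ and $\overline G(P)$.

For $P=\mathbb R^r$, these have the homotopy types of the topological families used above. By (7.1) and Lemma 2.4, local equivalences can thus be checked fibrewise over any $P$. In particular, by Lemma 3.2, both the source and the target of $c_S$ take open covers of $\mathcal U$ to colimits, up to local equivalence.

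**Definition 7.1.** Put $\mathbb T=G(\Psi)$. Let $\mathbb T^{\rm gl}\subset\mathbb T$ be defined by the following condition: at every point of $W\cap|g|$ lying on a wall in direction $a$, the projection $W\to\mathbb R^{\{a,\dots,N\}}$ is a submersion. Both objects are pointed by the termwise contractible subobject on which $W\cap|g|=\emptyset$.

For $a\le k$, the condition says that $W$ misses the wall. So $\mathbb T^{\rm gl}_m$ is contractible if one of $m_1,\dots,m_k$ is zero. By Lemma 8.1 below, $\mathbb T^{\rm gl}$ is an $N$-fold Segal space. It is therefore a $k$-fold monoid, that is, an $E_k$-algebra, in $n$-fold Segal spaces. Its completion as such is $\mathrm{Tang}^\theta_{n,k}$. This is the usual construction of embedded bordism categories [Lu, CS].

Let $\mathrm{Gr}_S\subset\mathrm{Gr}$ be the open set of planes complementary to $\mathbb R^S$. The family of all linear subspaces gives, by Lemma 2.4, a sheaf $\mathcal G$ of pointed flexible objects on $\mathrm{Gr}$, with stalks $L\overline G_V(\mathbb R^N)$.

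Over $\mathrm{Gr}_S$, the box $[-1,1]^S\times0$ defines a map from the constant sheaf $L\mathbb S^S$ to $\mathcal G$. It is an equivalence by Proposition 6.1. So $\mathcal G$ is a local system.

**Theorem 7.2.** In pointed flexible objects there is an equivalence
$$L\mathbb T\simeq\operatorname*{colim}_{x\in X}\mathcal G(\theta x),$$
natural in $\theta$.

*Proof.* Regard $X$ as the smooth space of continuous maps to $X$ whose projection to $\mathrm{Gr}$ is smooth. This does not change its homotopy type over any open subset of $\mathrm{Gr}$. Map $X$ to $\Psi$ by sending $x$ to the plane $\theta(x)$ with constant structure $x$.

By (7.1) and Lemma 2.4, $L\overline G(X)$ is the stated colimit. We must show that $\overline G(X)\to\overline G(\Psi)\simeq\mathbb T$ is a local equivalence.

For $\Omega\subset\mathrm{Gr}$ open, let $\mathcal U_\Omega$ be the domain with those points of $W$ removed whose tangent plane is not in $\Omega$. This makes sense over $X$ and over $\Psi$. By descent for the cover by the $\mathrm{Gr}_S$, it suffices to compare the two objects $\overline G(\mathcal U_\Omega)$ when $\Omega\subset\mathrm{Gr}_S$.

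*The spaces $E_S(\mathcal U_\Omega)$ agree.* In both cases, this is equivalent to the space of tangles with a marked point $q$ such that $T_qW\in\Omega$. Translate $q$ to the origin. Then pass to $s^{-1}W$, with structure $v\mapsto\lambda(sv)$, and let $s$ go from $1$ to $0$. This is a smooth family ending at the tangent plane with constant structure. So both spaces deform onto $\theta^{-1}\Omega$.

Over $X$, the map $c_S$ is a local equivalence by Proposition 6.1, applied fibrewise. It remains to prove the same over $\Psi$.

*Reduction to charts.* Choose bounded open boxes $J\subset\mathbb R^S$ and $I,I'\subset\mathbb R^{S^c}$ with $\bar I\subset I'$. Let $\mathcal O\subset\Psi$ be the open subspace of tangles that are defined on $\bar J\times\bar I'$, and there are transverse to $\mathbb R^S$ and equal to the graph of a map $f:\bar I'\to J$. Call $\mathcal O\times(J\times I)$ a *chart*.

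The charts and the complement of $W$ cover $\mathcal U_\Omega$. On open sets missing $W$, both sides of $c_S$ are trivial. So by descent we need only treat an intersection $\mathcal U$ of $\mathcal U_\Omega$ with a finite nonempty collection of charts.

*Polynomial approximation.* Fix one of these charts. Let $\mathcal U^{\rm pol}$ be the restriction of $\mathcal U$ to the parameters for which $f|_I$ is polynomial. On $\mathcal U^{\rm pol}$, the map $c_S$ is a local equivalence by Proposition 6.1, applied fibrewise. We claim that $\mathcal U^{\rm pol}\to\mathcal U$ induces termwise weak equivalences on $G(-)$, on $G(-\setminus W)$ and on $E_S(-)$.

Take a compact family in one of these smooth spaces. Let $\chi$ be a cutoff function supported in $I'$ and equal to $1$ on $I$. Let $\beta_d$ be the Bernstein approximation operator of degree $d$ on $\bar I'$. Deform the graphs through
$$f_s=f+s\chi\,(\beta_df-f),\qquad0\le s\le1,$$
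and lift the deformation to $\theta$-structures, using that $\theta$ is a fibration.

As $d\to\infty$, we have $\beta_df\to f$ in $C^1$, uniformly over the family. All the conditions defining our spaces are $C^1$-open conditions on compact sets. So for large $d$ the deformation preserves them. It ends at functions that are polynomial on $I$, and functions that were polynomial on $I$ stay so throughout. Hence all relative homotopy groups vanish. This proves the claim and the theorem. ∎

## 8. Folding

We now compare $\mathbb T$ with $\mathbb T^{\rm gl}$. Let $1\le i\le j\le N$. For a set $B$ of directions, let $a$ be the least positive integer not in $B$, and put
$$B^{i,j}=\begin{cases}\{1,\dots,a-1\}&\text{if }a<i,\\ B\setminus\{i+1,\dots,j\}&\text{if }a=i,\\ B&\text{if }a>i.\end{cases}$$
This is monotone in $B$. So requiring $W$ to be transverse to $\mathbb R^{B(\sigma)^{i,j}}$ along each face $\sigma$ defines a wall system. Let $\mathbb T^{i,j}\subset\mathbb T$ be the resulting subobject. Then
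$$\mathbb T^{1,1}=\mathbb T,\qquad\mathbb T^{i,N}=\mathbb T^{i+1,i+1},\qquad\mathbb T^{N,N}=\mathbb T^{\rm gl}.$$

Below we describe deformations of underlying manifolds. Near the compact box in question, each is a locally trivial family of manifolds with corners. Since $\theta$ is a fibration, each lifts to $\theta$-structures, extending any lift already given near a union of faces.

Let $\mathbb T'$ be one of the $\mathbb T^{i,j}$. For a fixed grid $g$ with distinct walls, let $\mathbb T'(g)$ be the smooth space of germs along $|g|$ of tangles for which $g$ is allowed.

**Lemma 8.1.**

(a) If $g$ has degree $m$, then $\mathbb T'(g)\simeq\mathbb T'_m$, compatibly with passing to subgrids.

(b) Restriction from $\mathbb T'(g)$ to the germs along any set of parallel walls has the concordance lifting property.

(c) The subspace of $\mathbb T'(g)$ on which $g$ is an $l$-cylinder maps by a weak equivalence to the space of germs along any wall in direction $l$.

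Consequently $\mathbb T'$ is an $N$-uple Segal space, and $\mathbb T^{\rm gl}$ is an $N$-fold Segal space.

*Proof.* (a) In a compact family, the walls can be made distinct by adding $r\varepsilon$ to the $r$th wall. Grids with distinct walls can be carried to $g$ by isotopies acting on each coordinate separately, and these preserve all the conditions. Passing to germs is a weak equivalence because shrinking the domain $U$ is a concordance.

(b) Suppose we are given a family, and a concordance $W_s$ of its germ along the wall $x_l=c$. By openness, there is a thin slab around the wall in which all cross-sections are allowed for all $W_s$. Its thickness may depend on the parameter. Choose a cutoff function $\chi(x_l)$ supported in the slab and equal to $1$ near $c$.

At time $s$, replace the cross-section at $c'$ by that of $W_{\chi(c')s}$. All cross-sections in the slab are allowed, so by monotonicity the whole grid is allowed. This is the required lift. Distinct walls are treated in disjoint slabs.

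(c) Pull back along $x_l\mapsto c+s(x_l-c)$ for $0\le s\le1$. This deforms both spaces of underlying manifolds onto the tangles that are products in direction $l$. The spaces of $\theta$-structures also agree, because a cylinder deformation retracts onto its cross-section.

Germs glue strictly along a wall, so (a) and (b) give the Segal conditions. In $\mathbb T^{\rm gl}$, a grid with $m_a=0$ is a cylinder in all later directions. So (c) gives the constancy conditions. ∎

**Lemma 8.2.** Let $i<j$, and let $\mathbb E$ be an $\{i,j\}$-slice of $\mathbb T^{i,j-1}$, with $i$ horizontal.

(a) The corresponding slice of $\mathbb T^{i,j}$ is $\mathrm{Hor}\,\mathbb E$.

(b) Every vertical arrow of $\mathbb E$ has a companion and a conjoint.

*Proof.* (a) By the formula for $B^{i,j}$, a grid of $\mathbb T^{i,j-1}$ lies in $\mathbb T^{i,j}$ exactly when each of its walls in direction $i$ is a $j$-cylinder. By Lemma 8.1(b), the strict pullback imposing this condition is a homotopy pullback. By Lemma 8.1(c), the cylinders in $\mathbb E_{0,b}$ form a space equivalent to $\mathbb E_{0,0}$. This is the formula for $\mathrm{Hor}\,\mathbb E$.

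(b) Let $z$ denote the remaining coordinates. Represent the arrow by a tangle $W$ near $\{0\}\times[0,1]\times|\gamma|$, and let $M$ be its cross-section at $x_i=0$.

Pull $M$ back along a smooth map $\mathbb R\to[0,1]$ that is $0$ below $1/3$, is $1$ above $2/3$, and has positive derivative in between. The ends of the arrow are allowed, so the linear homotopy to this map deforms the arrow through allowed ones. We may thus assume that $M$ is defined for all $x_j$ and is a product outside $[1/3,2/3]$. Put
$$W^\pm=\{(x_i,x_j,z):(x_j\pm x_i,z)\in M\}.$$
As a vertical arrow at $x_i=0$, this is homotopic to $W$. First deform $W$ to $\mathbb R\times M$, and then use $x_j\pm sx_i$.

Consider planar grids with no vertex in the band $1/3\le x_j\pm x_i\le2/3$. Their products with $\gamma$ are allowed for $W^\pm$. To check this, let $A$ be the direction set of a face of $\gamma$.

- Faces of direction $A$ lie over the product ends of $M$, which are allowed.
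- Faces of direction $A\cup\{j\}$ are allowed by the hypothesis on $M$.
- Faces of direction $A\cup\{i,j\}$ are allowed by monotonicity.
- Faces of direction $A\cup\{i\}$ are allowed because replacing $i$ by $j$ in $(A\cup\{i\})^{i,j-1}$ gives a set containing $(A\cup\{j\})^{i,j-1}$.

Record on which side of the band each vertex lies. Each monotone pattern corresponds to a nonempty convex set of grids, so these planar grids form a model of $\mathsf C^\pm$. We obtain maps $\mathsf C^\pm\to\mathbb E$ with the given vertical arrow. ∎

**Proposition 8.3.** Let $\mathbb D=\mathrm{Sq}^N\mathcal B$ for an $(\infty,N)$-category $\mathcal B$. Then restriction $\mathrm{Map}(\mathbb T,\mathbb D)\to\mathrm{Map}(\mathbb T^{\rm gl},\mathbb D)$ is an equivalence.

*Proof.* Consider one inclusion $\mathbb T^{i,j}\subset\mathbb T^{i,j-1}$. By Lemmas 8.2 and 2.3 and slicing, restriction along it is a monomorphism. A map $\mathbb T^{i,j}\to\mathbb D$ extends if, in each $\{i,j\}$-slice, it sends companions of vertical arrows to companions. We show that this always holds.

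A vertical arrow $v$ has $m_i=0$, so it is a cylinder in the directions $i+1,\dots,j-1$. By Lemma 8.1(c), it is homotopic to a degeneracy of an arrow $v_0$ in the slice where these degrees vanish. A companion of $v$ is then the degeneracy of a companion of $v_0$.

When these degrees vanish, the $\{i,j\}$-slice of $\mathbb D$ has the form $\mathrm{Sq}^2\mathcal K$, because $[0]$ is the unit for $\otimes$. There every horizontal arrow is a companion. Degeneracies preserve companions, so the condition holds. ∎

## 9. Proofs of the main results

**Proof of Theorem B.** Let $\mathcal B=B^k\mathcal C$ be the $k$-fold delooping [Hau, §10]. It is a pointed $(\infty,N)$-category with adjoints in all dimensions below $N$. By Lemma 2.2, $\mathbb D=\mathrm{Sq}^N\mathcal B$ is flexible. Define
$$\mathcal F_{\mathcal C}(V)=\mathrm{Map}_*(\mathcal G(V),\mathbb D).$$
Delooping, (Q3), Proposition 8.3 and Theorem 7.2 give, in that order,
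$$\begin{aligned}\mathrm{Map}_{E_k}(\mathrm{Tang}^\theta_{n,k},\mathcal C)&\simeq\mathrm{Map}_*(\mathbb T^{\rm gl},\mathcal B)\\&\simeq\mathrm{Map}_*(\mathbb T^{\rm gl},\mathbb D)\\&\simeq\mathrm{Map}_*(\mathbb T,\mathbb D)\\&\simeq\Gamma(X;\theta^*\mathcal F_{\mathcal C}).\end{aligned}$$

Let $S_0=\{1,\dots,k\}$. Then $\mathcal G(V_0)=L\mathbb S^{S_0}$. So $\mathcal F_{\mathcal C}(V_0)$ is the space of $S_0$-cubes in $\mathbb D$ with trivialized boundary. By (Q3), this is $(\Omega^k\mathcal B)^\simeq=\mathcal C^\simeq$. ∎

**Proof of Theorem A.** For the path fibration, $X$ is contractible. So the space of sections in Theorem B is the fibre at the constant path. By construction, the map to this fibre evaluates a field theory on the box $[-1,1]^k\times0$ transverse to $V_0$. This box represents the standard framed point.

It remains to show that $\mathrm{Tang}^\theta_{n,k}$ has duals. Let $0<r<N$. Take the $\{r,r+1\}$-slice $\mathbb E$ of $\mathbb T^{r,r}$ with degree $1$ in the earlier directions and degree $0$ in the later ones. By Lemma 8.2(a), $\mathrm{Hor}\,\mathbb E$ is the corresponding slice of $\mathbb T^{r,r+1}$, which equals that of $\mathbb T^{\rm gl}$. Its arrows are the $r$-morphisms of $\mathbb T^{\rm gl}$.

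The conditions defining $\mathbb E$ are symmetric in its two directions. So the proof of Lemma 8.2(b) applies to horizontal arrows too. Every horizontal arrow is therefore a companion of one vertical arrow and a conjoint of another. Each of these vertical arrows has both a companion and a conjoint, and the companion and conjoint of a vertical arrow are adjoint in $\mathrm{Hor}\,\mathbb E$ [Sh]. Hence every $r$-morphism has both adjoints. ∎

**Proof of Corollary C.** Let $\theta$ be a fibration over $BO(n)=\bigcup_k\mathrm{Gr}_n(\mathbb R^{n+k})$, with restrictions $\theta_k$. The bordism category $\mathrm{Bord}^\theta_n$ is the colimit of the categories $\mathrm{Tang}^{\theta_k}_{n,k}$ under $W\mapsto0\times W$. Its symmetric monoidal structure is given by the compatible $E_k$-structures (compare [AF1, CS]). Since $E_\infty=\operatorname{colim}_jE_j$,
$$\begin{aligned}\mathrm{Map}^\otimes(\mathrm{Bord}^\theta_n,\mathcal C)&\simeq\lim_j\lim_{k\ge j}\mathrm{Map}_{E_j}(\mathrm{Tang}^{\theta_k}_{n,k},\mathcal C)\\&\simeq\lim_k\mathrm{Map}_{E_k}(\mathrm{Tang}^{\theta_k}_{n,k},\mathcal C).\end{aligned}$$

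For framings, compactness allows us to use the path fibrations of the finite Grassmannians instead of the $\theta_k$. Theorem A then identifies the tower with the constant tower $\mathcal C^\simeq$.

For general $\theta$, Theorem B shows that this mapping space takes colimits of spaces over $BO(n)$ to limits. It is therefore the space of sections of the local system on $BO(n)$ given by its values on points. That local system has fibre $\mathcal C^\simeq$, so it is an action of $O(n)$ on $\mathcal C^\simeq$. Its sections over $BH$ are the homotopy fixed points. ∎
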